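\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pos}{pos}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\gromprod}[3]{\left(#2\cdot#3\right)_{#1}}

\newcounter{dummy}\numberwithin{dummy}{section}
\newtheorem{lem}[dummy]{Lemma}
\newtheorem{cor}[dummy]{Corollary}
\newtheorem{thm}[dummy]{Theorem}
\newtheorem{prop}[dummy]{Proposition}
\newtheorem{defn}[dummy]{Definition}

\title{Deciding isomorphism of hyperbolic groups\\ in elementary time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the isomorphism problem for hyperbolic groups, given by Dehn
presentations and with torsion allowed, can be solved in elementary time. If two
such groups are isomorphic then some isomorphism and its inverse send generators
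to words whose length is bounded by a tower of exponentials of fixed height, so
it is enough to search two large balls in the Cayley graphs. We also obtain an
effective form of the finiteness theorem for embeddings of a one-ended group in
a hyperbolic group. The proof uses neither JSJ decompositions nor Makanin's
algorithm.
\end{abstract}

\section{Introduction}

No algorithm can decide whether two arbitrary finite presentations define the
same group, but for hyperbolic groups there is such an algorithm. The first was
found by Sela~\cite{sela95}, for torsion-free groups with no small action on a
real tree. Dahmani and Groves~\cite{dahmanigroves08} treated all torsion-free
hyperbolic groups, and Dahmani and Guirardel~\cite{dahmaniguirardel11} removed
the restriction on torsion. These solutions cut the groups into rigid pieces and
compare the pieces, and they are the main reason for wanting to compute
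canonical splittings. Splittings over finite groups are found by an algorithm of
Gerasimov; see~\cite{dahmanigroves08a}. Barrett~\cite{barrett18} computed
Bowditch's JSJ decomposition over virtually cyclic subgroups by examining large
balls in the Cayley graph.

None of these algorithms comes with a b�ound on its running time. Each of them
runs several searches in parallel, and one search is known to succeed because of
a compactness argument, concerning an action on a real tree or the local
connectedness of the boundary, that does not say how long it takes. Bounds are
known for neighbouring problems. Isomorphism of virtually free groups given by
virtually free presentations is in PSPACE~\cite{senizerguesweiss18},
homeomorphism of closed oriented 3-manifolds can be decided in elementary
time~\cite{kuperberg19}, and equations in a fixed hyperbolic group can be solved
in PSPACE~\cite{ciobanuelder21}. For the isomorphism problem we know of no
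earlier bound, even a primitive recursive one, and even for torsion-free
one-ended hyperbolic groups.

In this paper we give an elementary bound for all hyperbolic groups. We call a
function \emph{elementary} if it is bounded above by a tower of exponentials of
fixed height. A \emph{marked group} is a group with a finite generating set. It
has \emph{size at most $n$} if it has at most $n$ generators and its Cayley graph
is $n$-hyperbolic. For a homomorphism $\phi$ of marked groups, $\|\phi\|$ is the
greatest word length of the image of a generator.

\begin{thm}\label{thm:main}
There is an elementary function $F$ with the following property. If two marked
groups of size at most $n$ are isomorphic, then there is an isomorphism $\phi$
between them with $\|\phi\| \leq F(n)$ and $\|\phi^{-1}\| \leq F(n)$.
\end{thm}

\begin{cor}\label{cor:algorithm}
There is an algorithm that takes as input two Dehn presentations, decides
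whether they define isomorphic groups, and returns an isomorphism if they do.
Its running time is an elementary function of the length of the input.
\end{cor}

The algorithm simply tries all maps permitted by Theorem~\ref{thm:main}. In
particular we obtain a new proof that the problem is decidable. An arbitrary
presentation of a hyperbolic group can be converted into a Dehn
presentation~\cite{papasoglu96}, but the time needed for that has no computable
bound, because hyperbolicity is undecidable.

A finitely presented one-ended group has only finitely many embeddings in a
hyperbolic group, up to automorphisms of the source and conjugation in the
target; see Rips and Sela~\cite{ripssela94} and Delzant~\cite{delzant95}.
Delzant's argument controls the \emph{image} of an embedding effectively. For an
isomorphism the image carries no information, and what is needed is control of
the \emph{map}. The next theorem provides this. We write $\ad(h)$ for conjugation
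by $h$.

\begin{thm}\label{thm:embedding}
There is an elementary function $F$ with the following property. Let $G$ be a
one-ended group with a presentation of length at most $n$, let $H$ be a marked
group of size at most $n$ and let $\phi\colon G \to H$ be an injective
homomorphism. Then there exist $\alpha \in \Aut(G)$ and $h \in H$ with
$\|\ad(h)\phi\alpha\| \leq F(n)$.
\end{thm}

The idea is to join the given generating set of $G$ to one with short image by a
chain of generating sets. The chain may be arbitrarily long, but each step
changes word lengths by a bounded factor, and $G$ has a presentation of bounded
length on each set in the chain. When a presentation occurs twice there is an
automorphism of $G$ taking one generating set to the other, and we cut out the
part of the chain between them. What remains has bounded length.

To build the chain we represent the images of the generators by paths that
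cancel along bands in each relator, and identify the two sides of each band
gradually, one length scale at a time. It is essential to stop each band at the
right place at each scale, since otherwise the intermediate presentations grow.
We choose these places by a rule that depends only on the nearby part of the
path. The rule fails where the path is highly periodic, and we show that such
periodicity can be removed by a Dehn twist.

Several of the ingredients have well known sources. The bands come from the
canonical representatives of Rips and Sela~\cite{ripssela95}, extended to groups
with torsion in~\cite{dahmaniguirardel10}, and collapsing them is Delzant's
idea~\cite{delzant95}. That a repeated state of an elimination process gives an
automorphism goes back to Razborov~\cite{razborov84}; Touikan~\cite{touikan18}
uses such processes to detect splittings. Local rules of the kind we use are
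standard in the study of strings~\cite{kempakociumaka19}, and our way of keeping
the presentations small is modelled on Je\.z's method for word
equations~\cite{jez16}. Our treatment of periodicity is a version of Bulitko's
bound on the exponent of periodicity (see~\cite{koscielskipacholski96}), with the
additional requirement that the shortening be induced by an automorphism.

In section~\ref{sec:bands} we define band systems and the graphs associated to
them. Section~\ref{sec:shortening} contains the main technical result,
Theorem~\ref{thm:shortening}, which holds for every finitely presented group with
a bound on the orders of its finite subgroups. In section~\ref{sec:canonical} we
give a short construction of canonical representatives in which the constants
are visibly elementary. In section~\ref{sec:oneended} we prove
Theorem~\ref{thm:embedding} and the one-ended case of Theorem~\ref{thm:main}. In
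section~\ref{sec:general} we apply Theorem~\ref{thm:shortening} again, to bound
the size of a Stallings--Dunwoody decomposition, and complete the proof.

We have not tried to minimise the height of the tower. It would be interesting to
know the true complexity of the problem, and whether Bowditch's JSJ decomposition
can also be computed in elementary time.

\section{Generating sets and band systems}\label{sec:bands}

Each part of the paper has a few integer parameters, which we name as they
arise. A quantity is \emph{bounded} if it is at most an elementary function of
these parameters, the function being independent of all other data. Only a fixed
number of such functions will be composed with each other. Quasi-isometries are
called bounded if their constants are.

\subsection{Generating sets}

A graph is $\delta$-hyperbolic if, for any geodesics $[x,y]$ and $[x,z]$ and any
$t$ at most the Gromov product $\gromprod{x}{y}{z}$, the points of the two
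geodesics at distance $t$ from $x$ are within $\delta$ of each other. The
following facts are standard, and the usual proofs give explicit elementary
constants; see~\cite[III.H.1--2, III.$\Gamma$.2--3]{bridsonhaefliger99} and,
for (3),~\cite{bridsonhowie05}.

\begin{lem}\label{lem:standard}
Let $\Gamma$ be a marked group of size at most $n$. The parameters are $n$ and
$m$.
\begin{enumerate}
\item $\Gamma$ has a presentation of bounded length on its generators.
\item Every finite subgroup is conjugate into a ball of bounded radius.
\item If two tuples, each with at most $m$ entries of length at most $m$, are
conjugate, then they are conjugate by an element of bounded length.
\item A graph that is $(m,m)$-quasi-isometric to $\Gamma$ has bounded
hyperbolicity constant.
\end{enumerate}
Furthermore, a Dehn presentation of length at most $n$ defines a marked group of
bounded size.
\end{lem}

Two generating tuples of a group $G$ are \emph{$L$-close} if every entry of
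either is a word of length at most $L$ in the other. They are \emph{close} if $L$
is bounded.

\begin{lem}\label{lem:loops}
Let $\Sigma_0, \dots, \Sigma_k$ be generating tuples of $G$ such that consecutive
tuples are $L$-close. If they lie in at most $q$ orbits of a subgroup
$A \leq \Aut(G)$, then $\beta\Sigma_k$ is $L^q$-close to $\Sigma_0$ for some
$\beta \in A$.
\end{lem}

\begin{proof}
Join two orbits by an edge if they contain $L$-close tuples. Take a shortest path
from the orbit of $\Sigma_0$ to that of $\Sigma_k$. As $A$ preserves
$L$-closeness, this path lifts to a sequence of tuples starting at $\Sigma_0$.
\end{proof}

Tuples on which $G$ has the same presentation lie in the same $\Aut(G)$-orbit. So
the tuples on which $G$ has a presentation of bounded length lie in boundedly
many orbits. We write $\Aut_0(G)$ for the group of automorphisms whose
restriction to each finite subgroup agrees with some inner automorphism.

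We shall get generating tuples from the \v{S}varc--Milnor lemma, in the following
form. Let $G$ act on a connected graph $W$ with at most $m$ orbits of edges and
with vertex stabilisers of order at most $m$. For a vertex $w$, let
$\Sigma(W,w)$ list the elements that move $w$ a distance at most $2m+1$. This is
a generating tuple whose cardinality is bounded in terms of $m$, and the orbit
map is a bounded quasi-isometry. If $\pi_1W$ is normally generated by loops of
length at most $m$, then $G$ has a presentation of bounded length on
$\Sigma(W,w)$.

\subsection{Thin maps and bands}

In the rest of this section and in the next, $G$ is a group whose finite
subgroups have order at most $N$. It is given by a presentation with at most $n$
generators and $n$ relators, in which each relator has length two or three and no
generator is trivial. Any finite presentation can be put in this form at bounded
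cost, by adding generators for the prefixes of the relators and then deleting the
trivial generators. Let $X$ be the universal cover of the presentation complex.
The group $G$ acts freely on $X$, and we identify the vertex set with $G$. The
parameters are $n$, $N$ and the number $D$ in the next definition.

\begin{defn}
Let $G$ act on a graph $Y$, not necessarily locally finite, with finite vertex
stabilisers. An equivariant map $f\colon X^{(1)} \to Y$ is \emph{thin}, with
\emph{defect} at most $D$, if
\begin{enumerate}
\item it sends vertices to vertices with trivial stabiliser and edges to reduced
edge paths, and
\item the boundary of each 2-cell is sent to a loop whose cyclic reduction has
length at most $D$.
\end{enumerate}
These cyclically reduced loops are the \emph{residues} of $f$. The \emph{weight}
of $f$ is the sum of the lengths $|f(e)|$ over one edge $e$ from each orbit.
\end{defn}

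No edge is sent to a constant path, and we parametrise $e$ by $[0,|f(e)|]$. Carry
out the cyclic reduction in one 2-cell from each orbit: cancel the first side
against the second, then the result against the third side, if there is one, and
then the two ends against each other. The cancelled letters form at most six
\emph{bands}. A band is a pair of subintervals of sides, its \emph{bases}, that
are sent to the same path. We draw it in the 2-cell as a family of disjoint
\emph{arcs} joining corresponding points of the bases. Different bands do not
cross, and the uncancelled letters all lie on one complementary region.

The translates of these bands form the \emph{full system}. A \emph{band system}
$B$ is obtained from it by equivariantly deleting some bands and shrinking others
to sub-bands with integer endpoints. The complementary regions of $B$ in the
2-cells are its \emph{holes}. A point of an edge is \emph{exposed} if, in some
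side of a 2-cell that lies on that edge, it is not in the interior of a base. The
arcs of $B$ generate an equivalence relation on $X^{(1)}$, whose classes we call
\emph{$B$-classes}. The map $f$ is constant on each class. Since $X$ is cocompact
and vertex stabilisers in $Y$ are finite, the classes are finite.

Call a point \emph{singular} if it is a vertex of $X$ or an end of a base, and
call it a \emph{cut point} if its class contains a singular point. The cut points
divide the edges of $X$ into \emph{pieces}, and the bands match pieces with
pieces. No piece is equivalent to its own reverse, because its image is a reduced
path. So the quotient of $X^{(1)}$ is a graph $W(B)$, whose vertices are the
classes of cut points and whose edges are the classes of pieces. We give each
edge of $W(B)$ length one, however long the corresponding pieces are. The map $f$
factors through $W(B)$. A \emph{bridge} is an edge whose interior separates.

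\begin{lem}\label{lem:quotient}
The graph $W(B)$ has boundedly many orbits of edges, and its vertex stabilisers
have order at most $N$. The boundaries of the holes normally generate its
fundamental group. Every edge that is not a bridge is represented by an exposed
piece.
\end{lem}

\begin{proof}
There are boundedly many orbits of singular points. Given a piece, follow a
shortest chain of arcs from one of its ends to a singular point. Each arc starts
in the interior of a base, so the piece is carried along the chain. Thus every
piece is equivalent to one adjacent to a singular point, which gives the first
claim. A vertex stabiliser fixes a vertex of $Y$, so it is finite.

Attach the holes to $W(B)$ as 2-cells. Collapsing the arcs defines a map from $X$
onto the resulting complex. Every edge loop lifts to a loop in $X$ made of pieces
and arcs, so the complex is simply connected. An edge with no exposed
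representative lies on no 2-cell, so it is a bridge.
\end{proof}

\subsection{Comparing band systems}

Write $B \subset B'$ if each band of $B$ is a sub-band of a band of $B'$.

\begin{lem}\label{lem:compare}
Let $B \subset B'$. Suppose that at most $m$ orbits of points are both exposed by
$B$ and cut points for $B$ or $B'$, and take $m$ as a further parameter. Then the
holes of $B$ and $B'$ have bounded length in $W(B)$ and $W(B')$ respectively, and
the quotient map $W(B) \to W(B')$ is a bounded quasi-isometry.
\end{lem}

\begin{proof}
An edge of $X$ contains at most one point of each orbit, and a point exposed by
$B'$ is exposed by $B$. The claim about holes follows.

Consider an edge of $W(B)$. If it is represented by an exposed piece, then it
contains at most $m$ cut points for $B'$. If it is not, then the $B'$-class of
each of its interior points equals the $B$-class and contains no singular point
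for $B'$. In either case its image in $W(B')$ has bounded length.

Conversely, consider a piece for $B'$. It maps onto an edge of $W(B')$, and the
stabiliser of that edge preserves the distance to the nearer end of the piece. So
the interior of the piece contains at most two points from each orbit of vertices
of $W(B)$, and it has bounded length in $W(B)$.

It remains to bound the diameter in $W(B)$ of a $B'$-class of cut points. Such a
class is connected by arcs of $B'$. An arc of $B$ joins points with the same
image in $W(B)$. Each other arc lies in a hole of $B$, so its ends are a bounded
distance apart in $W(B)$. Its ends are exposed by $B$, so these other arcs fall
into boundedly many orbits. The class has stabiliser of order at most $N$, and
therefore contains boundedly many of them.
\end{proof}

\section{Shortening thin maps}\label{sec:shortening}

We now prove the main technical result. The bounds in it do not depend on the
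weight of the map.

\begin{thm}\label{thm:shortening}
Let $f\colon X^{(1)} \to Y$ be a thin map of defect at most $D$. Then there exist
an action of $G$ on a connected graph $W$, with boundedly many orbits of edges
and finite vertex stabilisers, an automorphism $\alpha$ of $G$, and an
$\alpha$-equivariant map $W \to Y$ sending vertices to vertices, such that
\begin{enumerate}
\item some orbit map $G \to W$ is a bounded quasi-isometry, and
\item each edge of $W$ that is not a bridge is sent to a subpath of a residue of
$f$.
\end{enumerate}
If the marked group $G$ has size at most $n$, then we may take
$\alpha \in \Aut_0(G)$.
\end{thm}

Let $Y_f$ be the quotient of $X^{(1)}$ by the full system, now with the classes
of \emph{all} integer points as its vertices, and let
$\pi\colon X^{(1)} \to Y_f$ be the quotient map. Then $f$ factors through $\pi$,
and $\pi$ sends edges to reduced paths. Two points have the same image under
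$\pi$ only if a chain of arcs joins them. For this reason we measure periodicity
in $Y_f$ and not in $Y$.

\begin{defn}
The \emph{exponent} of $f$ is the greatest integer $k$ for which there are an
integer $p \geq 1$, an element $c \in G$ and a subinterval $I$ of an edge, with
integer endpoints and of length $kp$, such that $\pi(t+p) = c\,\pi(t)$ whenever
$t$ and $t+p$ lie in $I$.
\end{defn}

\subsection{Removing periodicity}

\begin{prop}\label{prop:twist}
There is a bounded number $k_0$ with the following property. If $f$ has exponent
at least $k_0$, then there exist $\alpha \in \Aut_0(G)$ and an
$\alpha$-equivariant thin map $f'\colon X^{(1)} \to Y$ of smaller weight, each of
whose non-trivial residues is a residue of $f$.
\end{prop}

\begin{proof}
Let $I$, $p$ and $c$ be as in the definition of the exponent.

\emph{Step 1: lines and cores.} Extend $\pi|_I$ to a reduced path
$\ell\colon \reals \to Y_f$ with $\ell(t+p) = c\,\ell(t)$. We may suppose that $p$
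is the least positive shift of $\ell$ realised by an element of $G$. A \emph{line}
is a translate of $\ell$ or of its reverse, up to a shift of the parameter.

Put $K = N+2$. We claim that two lines that agree on an interval of length $Kp$
agree everywhere. Say that they are $\ell$ and $\ell'$, that they agree on
$[0,Kp]$, and that $\ell'(t+p) = c'\ell'(t)$. Let $P_j$ be the pointwise
stabiliser of $\ell[0,jp]$. Then $P_{j+1} = P_j \cap cP_jc^{-1}$ for $j \geq 1$.
Since $|P_1| \leq N$, we have $P_{j+1} = P_j$ for some $j \leq N$. Then $c$
normalises $P_j$, so $P_j$ fixes all of $\ell$. As $c^{-1}c' \in P_{K-1}$, the
claim follows.

A point $t$ of an edge of $X$ is a \emph{core point} if $[t-Kp,t+Kp]$ lies in
that edge and $\pi$ maps it along a line. We call this path the \emph{window} of
$t$. The components of the set of core points are the \emph{cores}. By the claim,
each core follows a single line, and distinct cores in an edge are more than $Kp$
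apart.

Let $B$ be the band system obtained by shortening each band by $Kp$ at both ends,
deleting those that are too short. The two ends of an arc of $B$ have the same
window, so if one is a core point then so is the other. The set exposed by $B$ is
a union of boundedly many orbits of intervals, each of length at most $(2K+D)p$.
Hence boundedly many orbits of cores contain an exposed point. We call these
cores \emph{exposed}. Any other core is matched, in each adjacent 2-cell, with
the whole of some core.

Form the union of the cores and of the arcs of $B$ that join core points. Let $Z$
be the component containing the middle of $I$, and let $E$ be its stabiliser. All
windows in $Z$ follow $\ell$, which orients the cores of $Z$. Let
$\epsilon\colon E \to \{\pm1\}$ record the effect of $E$ on this orientation, and
let $E^+$ be its kernel. If $c$ has infinite order then no non-trivial change of
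parameter preserves $\ell$. In that case there is a \emph{height function}
$\eta\colon Z \to \reals$, constant on arcs, with $\pi = \ell\eta$ on the cores,
and $E$ acts on the heights by isometries, discretely and with finite kernel.

\emph{Step 2: the periodicity is caused by $Z$.} Let $t_0, t_1, \dots$ be integer
core points of $I$ with $t_{i+1} = t_i + p$. By the definition of $Y_f$, the
points $t_i$ and $c^it_0$ are equivalent under the full system. If the $B$-class
of $t_0$ is its whole class in the full system, then the $B$-classes of all the
$t_i$ lie in one orbit. Otherwise each of these $B$-classes contains an exposed
point, whose window is a translate of the window of $t_0$ or of its reverse. By
the minimality of $p$, a core contains at most two points with such a window in
any half-open interval of length $p$. So there are boundedly many orbits of
exposed points with such a window. In either case, if $k_0$ is large enough, there
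are three points $t_i$, with bounded indices, whose $B$-classes lie in one orbit.

This has two consequences. First, $Z$ contains an exposed core. Otherwise the
distance from a core point to the nearer end of its core would be constant on
orbits of $B$-classes, whereas it takes each value at most twice on the $t_i$. It
follows that every core of $Z$ is matched with an exposed core by a chain of
matchings of whole cores.

Secondly, an element taking the $B$-class of $t_i$ to that of $t_j$ lies in $E$.
Among the elements relating our three classes, one lies in $E^+$. So if $c$ has
infinite order, some $g_0 \in E^+$ shifts heights by a non-zero bounded multiple
of $p$.

\emph{Step 3: linear equations.} Let $C$ be the closure of $X - GZ$. The
components of $C \cap Z$ are the \emph{walls}; they are made of arcs and of
exposed subintervals of cores. The closures of the components of the complement
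of $C$ in the cores of $Z$ are the \emph{stretches}. Each stretch runs, in the
positive direction, from one wall to another. The intersection of $Z$ with a band
is a union of rectangles, and the two bases of each rectangle run between the
same two walls.

Let $V$ be the space of $E$-invariant real functions on the stretches that have
equal sums over the two bases of every rectangle. Such a function is determined
by its values on the stretches in exposed cores. This identifies $V$ with a
subspace of $\reals^m$, where $m$ is bounded. It is cut out by equations that
equate the sums over two subintervals of exposed cores, and these have bounded
integer coefficients. Let $x \in \reals^m$ list the lengths of the stretches
divided by $p$. Then $x$ satisfies the equations up to a bounded error, which
comes from the exposed intervals. By Cramer's rule $x$ is a bounded distance from
$V$.

Extended by zero outside the stretches of $Z$, any $y \in V$ is a 1-cocycle on a
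subdivision of $X$. As $X$ is simply connected, there is a function $\psi_y$ on
the walls, unique up to a constant, that increases by $y(J)$ along each stretch
$J$. For $g \in E$ the function $\psi_y \circ g - \epsilon(g)\psi_y$ is constant.

If $c$ has finite order, put $V_0 = V$. If it has infinite order, put
\[
  \lambda(y) = \psi_y \circ g_0 - \psi_y, \qquad V_0 = \ker\lambda .
\]
In this case $\langle g_0 \rangle$ has finite index in $E^+$, so for $y \in V_0$
the function $\psi_y$ is $E^+$-invariant. After adding a constant we have
$\psi_y \circ g = \epsilon(g)\psi_y$ for all $g \in E$, and then $2\psi_y$ is
integral if $y$ is. Conversely, every function on the walls with this symmetry
comes from an element of $V_0$. So $V_0$ is spanned by vectors with entries in
$\{0,\pm1,\pm2\}$, and it too is cut out by bounded integer equations.

We claim that $x$ is a bounded distance from $V_0$. We may assume that $c$ has
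infinite order. If some wall has infinite stabiliser, then a power of $g_0$ fixes
it, so $\lambda = 0$ and $V_0 = V$. Otherwise each wall contains boundedly many
exposed intervals, so its heights fill an interval whose length is a bounded
multiple of $p$. The midpoints of these intervals, divided by $p$, form the
function $\psi_y$ for some $y \in V$ at bounded distance from $x$. By Step 2,
$\lambda(y)$ is bounded and non-zero. The space $V$ has a basis of bounded integer
vectors, on which $\lambda$ takes integer values. So subtracting a bounded
multiple of one of them from $y$ gives a point of $V_0$, proving the claim.

Thus $x$ lies in a polyhedron $\{y \geq 0 : \|Ay\|_\infty \leq b\}$, where $b$ is a
bounded integer and $A$ is a bounded integer matrix with kernel $V_0$. The
vertices of this polyhedron are bounded, and the extreme rays of its recession
cone are spanned by bounded integer vectors~\cite[\S10.2]{schrijver86}. So $x$ is
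the sum of a bounded non-negative vector and a non-negative combination of at
most $m$ such vectors. The core in the middle of $I$ is matched with an exposed
core, so some coordinate of $x$ is large when $k_0$ is large. We conclude that,
given any bounded $M$, we can choose $k_0$ bounded so that there is an integer
vector
\[
  r \in V_0, \qquad r \neq 0, \qquad 0 \leq Mr \leq x .
\]

\emph{Step 4: the twist.} Suppose first that $c$ has infinite order. The kernel
of the action of $E$ on heights has order at most $N$. Hence a bounded power $z$
of $g_0^{\pm1}$ satisfies $gzg^{-1} = z^{\epsilon(g)}$ for all $g \in E$ and shifts
heights by some $\tau > 0$. Take $M = 2\tau/p$, put $\psi = -2\psi_r$, and put
$z_F = z^{\psi(F)}$ for each wall $F$. Then $z_{gF} = gz_Fg^{-1}$ for $g \in E$,
and we use this formula to define $z_F$ for all translates of walls.

Let $T$ be the graph with a vertex for each component of $GZ$ and of $C$, and an
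edge for each translate of a wall. It is a tree because $X$ is simply connected.
Define $\gamma_v \in G$ for the vertices $v$ of $T$ by requiring that
$\gamma_Z = 1$ and that
\[
  \gamma_{C'} = \gamma_{Z'}z_F
\]
whenever the edge $F$ joins a component $Z'$ of $GZ$ to a component $C'$ of $C$.
The element $\alpha(g) = \gamma_{gv}\,g\,\gamma_v^{-1}$ does not change when $v$
is replaced by an adjacent vertex. So it is independent of $v$, and $\alpha$ is a
homomorphism.

Since $z_F$ stabilises $Z'$, the map $v \mapsto \gamma_v v$ preserves adjacency in
$T$. It is bijective on the edges at each vertex: at $C'$ this is clear, and at
$Z$ it holds because $\psi(zF) = \psi(F)$. So it is an $\alpha$-equivariant
automorphism of $T$ that preserves each orbit. The restriction of $\alpha$ to the
stabiliser of $v$ is $\ad(\gamma_v)$, which maps it isomorphically onto the
stabiliser of $\gamma_v v$. It follows that $\alpha$ is an automorphism. Finite
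subgroups fix vertices of $T$, so $\alpha \in \Aut_0(G)$.

Define $\pi'\colon X^{(1)} \to Y_f$ to be $\gamma_{C'}\pi$ on each component $C'$
of $C$. On a wall $F$ of $Z$ we then have $\pi' = \ell(\eta + \tau\psi(F))$. So we
can extend $\pi'$ over each stretch $J$ of $Z$ by a path along $\ell$ that is
shorter than $\pi(J)$ by $2\tau r(J)$; the new length is non-negative by the
choice of $M$. Extend $\alpha$-equivariantly to the translates of $Z$.

If $c$ has finite order, let $\tau$ be $p$ times that order, so that $\ell$ runs
repeatedly round a loop of length $\tau$. Take $M = 2\tau/p$ and $\alpha = 1$, and
obtain $\pi'$ from $\pi$ by deleting $2r(J)$ copies of this loop from each stretch
$J$ and its translates.

In both cases the two bases of each rectangle of $GZ$ still have the same image,
since $r \in V$. Cut a 2-cell along these rectangles. Each remaining region lies
in one component of $C$, so the image of its boundary has only been translated.
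In $Y$, the boundaries of all but one of these regions are null-homotopic, and
the last is freely homotopic to the residue. So we obtain $f'$ by composing
$\pi'$ with $Y_f \to Y$ and reducing the images of the edges. The weight has
decreased because $r \neq 0$.
\end{proof}

\subsection{Zipping one scale at a time}

\begin{prop}\label{prop:zip}
Suppose that $f$ has exponent less than $k_0$. Then there are band systems
$\emptyset = B_0 \subset B_1 \subset \dots \subset B_q$, ending with the full
system, such that each pair $B_i \subset B_{i+1}$ satisfies the hypothesis of
Lemma~\ref{lem:compare} with $m$ bounded.
\end{prop}

\begin{proof}
Let $s \geq 1$ be a power of $2$. All points in this proof are integer points. Let
$U_s$ be the set of points that lie on an uncancelled letter, or within $8s$ of an
end of a base of the full system. The number of orbits in $U_s$ is at most a
bounded multiple of $s$.

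If $[t-s,t+s]$ lies in an edge, define the \emph{type} of $t$ to be the path
$\pi|_{[t-s,t+s]}$, up to reversal and the action of $G$. Order the finitely many
types uniformly at random. Say that $t$ is \emph{selected} if it has least type
in some interval of length $s$ containing it, all of whose points have a type.
Every such interval contains a selected point. Whether $t$ is selected depends
only on $\pi|_{[t-2s,t+2s]}$, up to reversal and the action of $G$.

Suppose that two points of an edge, at distance $d>0$, have the same type with
the same orientation. Then $\pi(t+d) = c\,\pi(t)$ on an interval of length $2s+d$
for some $c \in G$, so $d > 2s/k_0$. An interval of length $s/2$ therefore
contains at most $k_0/2+2$ points of each type, and so contains at least
$s/(k_0+4)$ different types, provided its points have types. A selected point $t$
has least type in $[t-s/2,t]$ or in $[t,t+s/2]$, so $t$ is selected with
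probability at most $2(k_0+4)/s$. The expected number of orbits of selected points
in $U_s$ is thus bounded. Fix an order for which this number is at most its
expectation.

Now define a band system $B(s)$. In each base of the full system, consider the
selected points at distance at least $2s$ from both ends. These correspond under
the band. Keep the sub-band between the first and the last of them, and delete
the band if there are fewer than two. The set of selected points is invariant
under the arcs of $B(s)$ and contains the ends of its bases. So every cut point
for $B(s)$ is selected or is a vertex of $X$.

If a base of the full system is $[0,L]$ with $L > 6s$, then the corresponding base
of $B(s)$ contains $[3s,L-3s]$. In all cases it is contained in $[2s,L-2s]$. Hence
$B(2s) \subset B(s)$. Moreover every point exposed by $B(2s)$ lies in $U_s$, and
so also in $U_{2s}$. Boundedly many orbits of these points are selected at scale
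$s$ or $2s$, so the pair $B(2s) \subset B(s)$ is as required. For large $s$ the
system $B(s)$ is empty. Finally, $B(1)$ exposes only boundedly many orbits of
integer points, so we may take the full system as the next term after $B(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shortening}]
Consider the thin maps to $Y$ that are $\alpha_1$-equivariant for some
$\alpha_1 \in \Aut_0(G)$ and whose non-trivial residues are residues of $f$.
Choose one of least weight. By Proposition~\ref{prop:twist} its exponent is less
than $k_0$. Let $B_0 \subset \dots \subset B_q$ be given by
Proposition~\ref{prop:zip}, and put $\Sigma_i = \Sigma(W(B_i),1)$.

By Lemmas~\ref{lem:quotient} and~\ref{lem:compare}, $G$ has a presentation of
bounded length on each $\Sigma_i$, and consecutive tuples are close. Since
$W(B_0) = X^{(1)}$, the tuple $\Sigma_0$ is close to the given generators. By
Lemma~\ref{lem:loops} there is $\beta \in \Aut(G)$ such that $\beta\Sigma_q$ is
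close to the given generators. Let $W$ be $W(B_q)$, with $g$ acting as
$\beta^{-1}(g)$, and put $\alpha = \alpha_1\beta^{-1}$. Then (1) holds. A piece
exposed by the full system consists of uncancelled letters, so (2) follows from
Lemma~\ref{lem:quotient}.

Suppose now that $G$ has size at most $n$. Applying Lemma~\ref{lem:loops} to
$\Sigma_0,\dots,\Sigma_i$ shows that $G$, marked by $\Sigma_i$, has bounded size
for every $i$. List the elements of one finite subgroup from each conjugacy
class; by Lemma~\ref{lem:standard}(2) the list has bounded length. For each $i$,
conjugate each of these subgroups into a ball of bounded radius with respect to
$\Sigma_i$, and append the conjugated list to $\Sigma_i$. The enlarged tuples
still have presentations of bounded length, and consecutive ones are still close.
An automorphism taking one enlarged tuple to another lies in $\Aut_0(G)$. So
Lemma~\ref{lem:loops} now gives $\beta \in \Aut_0(G)$.
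\end{proof}

\section{Canonical representatives}\label{sec:canonical}

In this section we obtain a thin map from an embedding in a hyperbolic group.
Apart from the bounds, the result is due to Rips and Sela~\cite{ripssela95} and to
Dahmani and Guirardel~\cite{dahmaniguirardel10}. We define the cylinders by
Mineyev's averaging procedure~\cite{mineyev01}, which Lazarovich has also used in
place of canonical representatives~\cite{lazarovich23}. We then cut them into
slices as Rips and Sela do.

Let $H$ be a marked group of size at most $n$, and write $\delta = n$. Let $Y_H$ be
the graph whose vertices are the non-empty subsets of $H$ of diameter at most
$300\delta$, two being adjacent if their union is also such a subset. The group
$H$ acts on $Y_H$ with finite vertex stabilisers. Let $G$ and $X$ be as in
section~\ref{sec:bands}. The only parameter is $n$.

\begin{prop}\label{prop:canonical}
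For each injective homomorphism $\phi\colon G \to H$ there is a
$\phi$-equivariant thin map $X^{(1)} \to Y_H$ of bounded defect, whose weight is
at most a bounded multiple of $\|\phi\|$.
\end{prop}

\begin{proof}
\emph{Directions.} Put $\rho = 10\delta$, and let $v$ be the cardinality of a ball
of radius $2\delta$ in $H$. For $x,a \in H$ consider the following random walk,
starting at $a$. If the current point $y$ has $d(x,y) \leq \rho$, stop. Otherwise
let $k$ be the largest multiple of $\rho$ less than $d(x,y)$. Move to a uniformly
chosen element at distance $k$ from $x$ that is within $\delta$ of the point at
distance $k$ from $x$ on some geodesic $[x,y]$. There are at most $v$ choices. Let
$\nu(x,a)$ be the distribution of the final point.

By induction, each position of the walk is within $2\delta$ of the point of
$[x,a]$ at the same distance from $x$. So the walks from $a$ and from $a'$ are
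within $5\delta$ of each other at each multiple of $\rho$ below
$\gromprod{x}{a}{a'}$. At such a radius they have a common possible next position,
and they can be coupled to meet there with probability at least $1/v$. Hence the
total variation distance satisfies
\[
  d_{\mathrm{TV}}\bigl(\nu(x,a),\nu(x,a')\bigr)
  \leq (1-1/v)^{\gromprod{x}{a}{a'}/\rho-2}. \tag{$*$}
\]

\emph{Cylinders.} Let $\omega_{ab}(x)$ be the probability that
$\gromprod{x}{y}{y'} \leq 2\delta$, where $y$ and $y'$ are independent with
distributions $\nu(x,a)$ and $\nu(x,b)$. This is symmetric in $a$ and $b$ and is
$H$-equivariant. It equals $1$ if $x$ lies on a geodesic $[a,b]$, and it vanishes
if $\gromprod{x}{a}{b} \geq \rho$. So on its support
$d(a,x)+d(x,b) \leq d(a,b)+20\delta$ and $d(x,[a,b]) \leq 11\delta$.

Let $a,b,c$ be the images of the vertices of a triangle of $X$, in any order. If
$d(a,x) \leq \gromprod{a}{b}{c} - j$ then $\gromprod{x}{b}{c} \geq j$. Each sphere
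about $a$ meets the supports of $\omega_{ab}$ and $\omega_{ac}$ in boundedly many
points. So by $(*)$ there is a bounded $R$ such that
\[
  \sum_{d(a,x) \leq \gromprod{a}{b}{c} - R} |\omega_{ab}(x) - \omega_{ac}(x)|
  < \frac{1}{6n}.
\]
There are at most $n$ orbits of triangles. We can therefore choose
$\theta \in (0,1)$ that does not lie weakly between $\omega_{ab}(x)$ and
$\omega_{ac}(x)$ for any term of any of these sums. Put
$Z_{ab} = \{x : \omega_{ab}(x) > \theta\}$. Then $Z_{ab}$ and $Z_{ac}$ agree in the
ball of radius $\gromprod{a}{b}{c} - R$ about $a$.

\emph{Slices.} For $x,z \in Z_{ab}$ we have
$d(x,z) \leq |d(a,x)-d(a,z)| + 44\delta$. Write $z \prec x$ if
$d(x,z) > 100\delta$ and $d(a,z) < d(a,x)$. Any two points more than $100\delta$
apart are comparable, and exchanging $a$ and $b$ reverses $\prec$. Put
\[
  \pos_{ab}(x) = \#\{z \in Z_{ab} : z \prec x\} - \#\{z \in Z_{ab} : x \prec z\}.
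\]
If $d(a,x') > d(a,x) + 100\delta$ then $\pos_{ab}(x') > \pos_{ab}(x)$. The
\emph{slices} are the non-empty level sets of $\pos_{ab}$, taken in increasing
order. Since $Z_{ab}$ contains a geodesic $[a,b]$, the distances from $a$ to points
of consecutive slices differ by at most $202\delta$. So $\{a\}$, followed by the
slices, followed by $\{b\}$, is a path in $Y_H$, once any repetition at the ends
is deleted. It is reversed when $a$ and $b$ are exchanged. Send each edge of $X$
to the reduction of the path between the images of its ends. The weight is as
claimed.

It remains to bound the defect. Relators of length two have trivial residue. For
a triangle, write
\[
  \pos_{ab}(x) = 2\#\{z \in Z_{ab} : z \prec x\}
  + \#\{z \in Z_{ab} : d(x,z) \leq 100\delta\} - |Z_{ab}| .
\]
This shows that $\pos_{ab} - \pos_{ac}$ is constant on the points of $Z_{ab}$
within $\gromprod{a}{b}{c} - R - 100\delta$ of $a$. So the two sequences of slices
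agree up to the last slice that comes within
$\gromprod{a}{b}{c} - R - 200\delta$ of $a$. The same holds at $b$ and at $c$. As
$\gromprod{a}{b}{c} + \gromprod{b}{a}{c} = d(a,b)$, only boundedly many slices on
each side remain after cancellation at the corners.
\end{proof}

\section{One-ended groups}\label{sec:oneended}

In this section the parameter is $n$ unless we say otherwise. If $G$ acts on a
connected graph $W$, call the components of the complement of the open bridges
\emph{blocks}. Blocks are convex, and collapsing them gives a $G$-tree whose edges
are the bridges. If $G$ is one-ended and edge stabilisers are finite, then $G$
fixes a vertex of this tree, that is, it preserves a block.

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
The finite subgroups of $G$ have bounded order by Lemma~\ref{lem:standard}(2). Put
the presentation in the form used in section~\ref{sec:bands}, and apply
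Theorem~\ref{thm:shortening} to the thin map of Proposition~\ref{prop:canonical}.
We get an automorphism $\alpha$ and a $\phi\alpha$-equivariant map $W \to Y_H$. Let
$W_0$ be a $G$-invariant block. As $W$ has boundedly many orbits of edges, there
is a vertex $w$ of $W_0$ at bounded distance from the base point of the orbit map.
So each generator $s$ moves $w$ a bounded distance in $W_0$.

Every edge of $W_0$ is sent to a path of bounded length. Hence $\phi\alpha(s)$
moves the image of $w$ a bounded distance in $Y_H$. This image is a subset of $H$
of bounded diameter. If $h^{-1}$ is one of its elements, then
$h\,\phi\alpha(s)\,h^{-1}$ has bounded length.
\end{proof}

If $G$ also has bounded size, then the proof gives $\alpha \in \Aut_0(G)$. To
obtain a bound on the inverse of an isomorphism we need one more lemma.

\begin{lem}\label{lem:inverse}
Let $G$ be a one-ended marked group of size at most $n$ and let
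$\alpha \in \Aut(G)$. Then $\|\alpha^{-1}\|$ is bounded in terms of $n$ and
$\|\alpha\|$.
\end{lem}

\begin{proof}
For each $j \geq 0$ apply Proposition~\ref{prop:canonical} to
$\alpha^j\colon G \to G$. Let $W_j$ be the graph of the full band system of the
resulting map. Choose a vertex $w_j$ of an invariant block, at bounded distance
from the image of $1$, and let $\Sigma_j$ be the generating set
$\Sigma(W_j,w_j)$. As in the previous proof, $\alpha^j(\Sigma_j)$ is conjugate into
a ball whose radius is bounded in terms of $n$ alone. So there are $i<j$, bounded
in terms of $n$, such that $\alpha^i(\Sigma_i)$ and $\alpha^j(\Sigma_j)$ are
conjugate subsets of $G$. Thus some automorphism $\beta$, which differs from
$\alpha^{i-j}$ by an inner automorphism, maps $\Sigma_i$ onto $\Sigma_j$.

From now on take $\|\alpha\|$ as a further parameter. The thin maps for $\alpha^i$
and $\alpha^j$ have bounded weight. By Lemma~\ref{lem:compare}, applied to the
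empty system and the full system, $\Sigma_i$ and $\Sigma_j$ are close to the given
generators. So $\|\beta\|$ is bounded. The inner automorphism $\alpha^{j-i}\beta$
then has bounded norm, so by Lemma~\ref{lem:standard}(3) it equals $\ad(u)$ for
some $u$ of bounded length. Therefore
$\alpha^{-1} = \alpha^{j-i-1}\beta\ad(u^{-1})$ has bounded norm.
\end{proof}

Call an isomorphism \emph{bounded} if both it and its inverse have bounded norm.

\begin{prop}\label{prop:oneended}
Let $G$ and $H$ be one-ended marked groups of size at most $n$. For each
isomorphism $\phi\colon G \to H$ there is $\alpha \in \Aut_0(G)$ such that
$\phi\alpha$ is a bounded isomorphism.
\end{prop}

\begin{proof}
Inner automorphisms lie in $\Aut_0(G)$. So Theorem~\ref{thm:embedding} and the
remark after its proof give $\alpha \in \Aut_0(G)$ such that $\sigma = \phi\alpha$
has bounded norm. In the same way there is an isomorphism $\sigma'\colon H \to G$
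of bounded norm. By Lemma~\ref{lem:inverse},
$\sigma^{-1} = (\sigma'\sigma)^{-1}\sigma'$ has bounded norm.
\end{proof}

\section{Splittings over finite groups}\label{sec:general}

A \emph{Stallings--Dunwoody decomposition} is a finite graph of groups with finite
edge groups, in which each vertex group is finite or one-ended. Every finitely
presented group has one~\cite{dunwoody85}. A graph of groups is \emph{reduced} if
every edge whose group maps onto an adjacent vertex group is a loop. We call it
\emph{bounded} if it has boundedly many edges, its vertex groups are marked groups
of bounded size, and the images of its edge groups lie in balls of bounded radius.
Its fundamental group is then marked by the generators of the vertex groups and
the stable letters. A change of maximal tree changes this marking by a bounded
isomorphism.

\subsection{Bounding the decomposition}

\begin{prop}\label{prop:dunwoody}
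Let $G$ be a marked group of size at most $n$. Then there is a bounded isomorphism
from $G$ to the fundamental group of a bounded reduced Stallings--Dunwoody
decomposition.
\end{prop}

\begin{proof}
Let $T$ be the Bass--Serre tree of any Stallings--Dunwoody decomposition of $G$,
and let $v_0$ be a vertex. For each vertex $v$ of $T$, let $K_v$ be the complete
graph whose vertices are the half-edges of $T$ at $v$ and the elements $g \in G$
with $gv_0 = v$. Form $Y$ from the disjoint union of the $K_v$ by joining the two
halves of each edge of $T$ by an edge. The group $G$ acts on $Y$ with finite
vertex stabilisers.

Choose a presentation of $G$ of bounded length as in section~\ref{sec:bands}, and
map each edge of $X$ to the unique geodesic in $Y$ between its ends. Since $Y$ is
a tree of complete graphs, this is a thin map of defect at most $3$, and each
residue lies in a single $K_v$. Apply Theorem~\ref{thm:shortening}. Each block of
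$W$ is mapped into a single $K_v$, so the image of its stabiliser under $\alpha$
fixes a vertex of $T$.

Let $T'$ be the tree obtained by collapsing the blocks of $W$, and subdividing any
inverted edges. Its edge stabilisers are finite. Suppose that the stabiliser $P$
of a vertex of $T'$ is infinite. Then $P$ is contained in $\alpha^{-1}(Q)$ for a
one-ended vertex group $Q$ of $T$. The group $\alpha^{-1}(Q)$ fixes a vertex of
$T'$, and $P$ fixes only one vertex, so $P = \alpha^{-1}(Q)$. Thus $T'/G$ is a
Stallings--Dunwoody decomposition with boundedly many edges.

The graph $W$ is boundedly quasi-isometric to $G$, so it has bounded hyperbolicity
constant, and so do its blocks. Each block has boundedly many orbits of edges
under its stabiliser. So the \v{S}varc--Milnor generators make each vertex group a
marked group of bounded size. Lifting a maximal tree of $T'/G$ one edge at a time,
we can choose the representative bridges and the base points of the blocks in a
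ball of bounded radius in $W$. We can choose the stable letters to move this ball
a bounded distance. The graph of groups is then bounded, and its generators have
bounded length in $G$. Conversely, each generator of $G$ corresponds to a path of
bounded length in $W$. Reading off the blocks and bridges that this path crosses
expresses it as a word of bounded length in the generators of the graph of groups.

Finally, collapse edges until the graph of groups is reduced. Each collapse absorbs
a finite vertex group into a neighbouring vertex group, so the graph of groups and
the isomorphism remain bounded.
\end{proof}

\subsection{Comparing decompositions}

Let $e$ and $e'$ be ends of distinct edges of a graph of groups, attached at the
same vertex $v$ by injections $\iota_e$ and $\iota_{e'}$. Suppose that the image of
$\ad(u)\iota_e$ is contained in that of $\iota_{e'}$, for some $u$ in the group at
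$v$. A \emph{slide} moves $e$ to the opposite end $\bar e'$ of the second edge,
attaching it by $\iota_{\bar e'}\iota_{e'}^{-1}\ad(u)\iota_e$. It does not change
the vertex groups, the edge groups or the fundamental group. We use the following
special case of a theorem of Guirardel and Levitt, as do Dahmani and
Guirardel~\cite{dahmaniguirardel11}.

\begin{thm}\cite[Theorem 7.2]{guirardellevitt07}\label{thm:slides}
Any two reduced Stallings--Dunwoody decompositions of a finitely presented group
are related, up to isomorphism of their Bass--Serre trees, by a finite sequence of
slides.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:dunwoody} we may assume that the two groups are the
fundamental groups of bounded reduced Stallings--Dunwoody decompositions
$\mathcal{G}$ and $\mathcal{H}$.

Consider the graphs of groups with the same marked vertex groups and the same edge
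groups as $\mathcal{G}$. Call one \emph{normalised} if the images of its edge groups
lie in balls of radius $r$. By Lemma~\ref{lem:standard}(2) we can choose $r$ bounded
so that $\mathcal{G}$ is normalised, and so that any of these graphs of groups can be
normalised by composing its edge maps with inner automorphisms. There are boundedly
many normalised graphs of groups.

Call two of them \emph{adjacent} if one is obtained from the other by at most one
slide, followed by composing edge maps with inner automorphisms. The elements that
occur in this operation conjugate tuples of bounded length to tuples of bounded
length. By Lemma~\ref{lem:standard}(3) they can be replaced by elements of bounded
length without changing the result. So there is a bounded isomorphism between the
fundamental groups of adjacent graphs of groups.

By Theorem~\ref{thm:slides}, a chain of adjacent graphs of groups joins
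$\mathcal{G}$ to a normalised $\mathcal{G}'$ that is isomorphic to $\mathcal{H}$. A
shortest such chain has bounded length, so there is a bounded isomorphism
$\pi_1\mathcal{G} \to \pi_1\mathcal{G}'$.

The isomorphism from $\mathcal{G}'$ to $\mathcal{H}$ consists of an isomorphism of
the underlying graphs, isomorphisms $\phi_v$ of vertex groups and $\phi_e$ of edge
groups, and elements $u_e$ of the vertex groups of $\mathcal{H}$, such that
\[
  \phi_v\,\iota^{\mathcal{G}'}_e = \ad(u_e)\,\iota^{\mathcal{H}}_e\,\phi_e
\]
for each end $e$ of an edge at $v$. If the group at $v$ is finite then $\phi_v$ is
bounded. If it is one-ended, use Proposition~\ref{prop:oneended} to replace $\phi_v$
by a bounded isomorphism that agrees with it, up to conjugation, on each finite
subgroup. The displayed equations then hold for some new elements $u_e$, which can
be taken to have bounded length by Lemma~\ref{lem:standard}(3). These data define a
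bounded isomorphism $\pi_1\mathcal{G}' \to \pi_1\mathcal{H}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:algorithm}]
By Lemma~\ref{lem:standard} the two marked groups have size at most $n$, where $n$
is an elementary function of the length of the input. List all pairs of maps, one
in each direction, that send generators to words of length at most $F(n)$. For each
pair, use Dehn's algorithm to check whether both maps send relators to the identity
and whether both compositions fix the generators. By Theorem~\ref{thm:main}, some
pair passes this test if and only if the groups are isomorphic.
\end{proof}

\end{document}
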